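\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{ques}{Question}[section]
\newtheorem{rema}{Remark}

\def\RR{{\mathbb R}} \def\SS{{\mathbb S}} \def\TT{{\mathbb T}} \def\ZZ{{\mathbb Z}}
\def\cF{{\mathcal F}} \def\cI{{\mathcal I}} \def\cU{{\mathcal U}}
\def\La{\Lambda} \def\Ga{\Gamma}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}

\title[Sphere-filling circles and Anosov flows]{Sphere-filling circles at infinity and codimension one Anosov flows in dimension $5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We build a closed non-positively curved $4$-manifold whose fundamental group is hyperbolic and acts on a circle mapping equivariantly onto the $3$-sphere at infinity. This circle is assembled from infinitely many copies of the circle at infinity of a bifoliated plane.

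We then show, in any dimension, that such an action produces a smooth Anosov flow on the associated circle bundle.

As a consequence, there are codimension one Anosov flows on closed $5$-manifolds which are not suspensions: Verjovsky's conjecture, recently disproved in dimension $4$ by Fenley, Mann and Potrie, also fails in dimension $5$.
\end{abstract}

\maketitle

\noindent{\footnotesize\textbf{Codes AMS: 37D20-37E10-37C85-20F67}}

\section{Introduction}

\subsection{General presentation}
A plane endowed with two transverse foliations, possibly with saddles, has a canonical circle at infinity, and the symmetries of the foliations act on it: see Bonatti \cite{Bo}, and Fenley \cite{Fe1} for the orbit spaces of pseudo-Anosov flows. For a quasigeodesic pseudo-Anosov flow on a closed hyperbolic $3$-manifold, this circle maps continuously and equivariantly \emph{onto} the $2$-sphere at infinity. This was discovered by Cannon and Thurston \cite{CT} for suspensions, and extended in \cite{Fe1,Fe2,Fr}; see also \cite{CL}. The property makes sense for any Gromov hyperbolic group.

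\begin{defi}
A \emph{Peano circle} of a non-elementary hyperbolic group $G$ is an oriented circle $C$, with an action of $G$ by orientation preserving homeomorphisms and a continuous equivariant map $f\colon C\to\partial G$. It is \emph{minimal} if every orbit is dense in $C$.
\end{defi}

The map $f$, usually called a Cannon--Thurston map, is always onto, since $G$ acts minimally on $\partial G$.

These circles have a striking use. Verjovsky's conjecture, from 1970, predicted that every codimension one Anosov flow on a closed manifold of dimension at least $4$ is orbit equivalent to the suspension of a toral automorphism. Fenley, Mann and Potrie \cite{FMP} disproved it by turning Peano circles of hyperbolic $n$-manifolds into Anosov flows in dimension $n+1$. All their counterexamples have dimension $4$. The reason, as they point out, is that Peano circles of $n$-manifolds were known only for $n\leq 3$. For $n=4$, a surface bundle over a surface with hyperbolic fundamental group would provide one, by \cite{Mi}, but the existence of such a bundle is a well-known problem in itself.

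The purpose of this paper is to go beyond $n=3$ by another route.

\subsection{An invariant Peano curve in the $3$-sphere}

\begin{theo}\label{t.peano}
There is a closed Riemannian $4$-manifold $M$ of non-positive curvature, with $\chi(M)>0$, such that:
\begin{itemize}
\item $\pi_1(M)$ is a hyperbolic group, with boundary $\SS^3$;
\item $\pi_1(M)$ acts minimally on $\SS^1$, preserving the orientation, and there is a continuous equivariant surjection $\SS^1\to\SS^3$.
\end{itemize}
One can choose $\chi(M)$ arbitrarily large.
\end{theo}

\subsection{Codimension one Anosov flows}
In \cite{FMP} a smooth flow is obtained under two assumptions: the manifold has constant curvature, and the multiple points of $f$ have zero Lebesgue measure. We remove both of them.

\begin{theo}\label{t.flow}
Let $M$ be a closed manifold of non-positive curvature and of dimension $n\geq2$, whose fundamental group is hyperbolic and has a minimal Peano circle $C$. Then the circle bundle $E=(\tilde M\times C)/\pi_1(M)$ carries a $C^\infty$ structure and a $C^\infty$ Anosov flow with $\dim E^u=1$ and $\dim E^s=n-1$.
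\end{theo}

Our main result follows from these two theorems.

\begin{theo}\label{t.main}
There are infinitely many closed $5$-manifolds, pairwise not homotopy equivalent, carrying a $C^\infty$ codimension one Anosov flow which is not orbit equivalent to a suspension.
\end{theo}

\subsection{The idea of the construction}
We start with a fibered hyperbolic $3$-manifold $N$ and its Cannon--Thurston curve. For a suitable surface $S\subset N$, this curve runs once around the limit circle of $S$, and leaves it only for making loops. Each loop comes back to its starting point and stays on one side of the limit circle.

We call \emph{slab} the double cover of $N\times[-1,1]$ branched along $S\times\{0\}$. Its boundary consists of four copies of $N$. Running twice along every loop gives a Peano circle of the slab, which collapses onto the original circle for each of the four boundary components. A combination theorem (Theorem~\ref{t.tree}) then allows us to glue slabs along a $4$-valent graph.

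The resulting $4$-manifold has a hyperbolic fundamental group if no essential annulus crosses a long chain of slabs. An annulus over a closed geodesic $\gamma$ of $N$ is stopped by a slab if $\gamma$ crosses $S$. It has three ways to continue if $\gamma$ is homotopic into $S$, and one way otherwise. We choose the surface of each slab at random, in a family for which stopping is more than twice as likely as branching. The Lov\'asz local lemma then provides a gluing without long annuli.

Using branched covers for creating negative curvature is a classical idea, see \cite{GT,Br}. Amalgams of circular orders have been studied, without maps to the boundary, in \cite{CG}. The proof of Theorem~\ref{t.flow} follows the scheme of \cite{FMP}, including a change of coordinate on the circle which they attribute to Tholozan. Its main new step is a perturbation which contracts the flat strips.

\subsection{Higher dimensions}
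Theorem~\ref{t.flow} and Theorem~\ref{t.tree} hold in every dimension, but we do not know how to iterate the construction of $M$. One would need hypersurfaces of $M$ behaving as $S$ does and crossing every geodesic, including those in the branching surfaces. Thus the following question is not settled here.

\begin{ques}
Does Verjovsky's conjecture fail in every dimension $\geq 6$?
\end{ques}

\section{Background on Peano circles}

\subsection{Hyperbolic groups}
All hyperbolic groups below are torsion-free, and their boundaries carry visual metrics; our general reference is \cite{BH}. The stabilizer of a point of $\partial G$ is trivial or cyclic. The boundary of a quasiconvex subgroup $H$ is identified with its limit set $\La_H\subset\partial G$. Two quasiconvex subgroups with trivial intersection have disjoint limit sets \cite{GMRS}.

By following geodesic rays of $H$ one gets $\varepsilon_H>0$ with the following property: for every $\eta\in\La_H$ there is a sequence $g_n\in H$ tending to $\eta$ such that
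\begin{equation}\label{e.zoom}
\liminf_n d(g_n^{-1}\eta,g_n^{-1}\zeta)>\varepsilon_H\quad\mbox{for every }\zeta\in\partial G\setminus\{\eta\}.
\end{equation}

An action on a tree is \emph{acylindrical} if there is a bound on the length of the paths fixed by a non-trivial element. We use the Bestvina--Feighn theorem in the following form \cite{BF,Ka}: \emph{the fundamental group of a finite acylindrical graph of hyperbolic groups, whose edge groups are quasiconvex in the adjacent vertex groups, is hyperbolic, and the vertex groups are quasiconvex in it.}

\subsection{Minimal Peano circles}

\begin{lemm}\label{l.unique}
Let $H\subset G$ be a non-elementary subgroup acting minimally on a compact metric space $K$. Then any two continuous $H$-equivariant maps $f,f'\colon K\to\partial G$ are equal.
\end{lemm}
\begin{proof}
Take $x\in K$, and $g\in H\setminus\{1\}$ whose repelling point is neither $f(x)$ nor $f'(x)$. At an accumulation point of $(g^nx)_{n>0}$, both maps take as value the attracting point of $g$. So the closed invariant set $\{f=f'\}$ is not empty.
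\end{proof}

\begin{lemm}\label{l.arcs}
Let $(C,f)$ be a Peano circle of $G$, let $H\subset G$ be quasiconvex, and let $\cI$ be an $H$-invariant family of pairwise disjoint closed arcs of $C$. Then $f(I)\cap\La_H$ has at most two points, for every $I\in\cI$.
\end{lemm}
\begin{proof}
We may assume that $f(I)$ is not a point. Take $\eta\in f(I)\cap\La_H$ and $g_n$ as in (\ref{e.zoom}). For large $n$ one has $\diam f(g_n^{-1}I)>\varepsilon_H$. As $f$ is uniformly continuous, only finitely many arcs of $\cI$ have such a large image. After extraction, $g_n^{-1}I$ is therefore constant. The elements $g_ng_0^{-1}$ preserve $I$ and tend to $\eta$, so $\eta$ is in the limit set of the stabilizer of $I$. This stabilizer fixes the extremities of $I$, hence a point of $\partial G$. Thus its limit set has at most two points.
\end{proof}

\begin{lemm}\label{l.minimal}
If $G$ has a Peano circle, then it has a minimal one. For a minimal Peano circle, the fibers of $f$ are finite, of bounded cardinality.
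\end{lemm}
\begin{proof}
There is no finite orbit in $C$, because there is none in $\partial G$. So either the action is minimal, or it has a minimal Cantor set. In the second case $f$ is constant on each gap, by Lemma~\ref{l.arcs} applied with $H=G$. Collapsing the gaps gives a minimal Peano circle.

If the action is minimal, $f$ is constant on no non-degenerate arc. Assume that $f^{-1}(\eta)$ contains $m\geq 2$ points. They cut $C$ into $m$ arcs. By (\ref{e.zoom}), for large $n$ the images of these arcs by $f\circ g_n^{-1}$ all have diameter larger than $\varepsilon_G$. The uniform continuity of $f$ bounds $m$.
\end{proof}

\subsection{Collapses}
A map between oriented circles is \emph{monotone} if it is continuous, of degree one, and has a non-decreasing lift. Its fibers are closed arcs, possibly reduced to a point. Each fiber has a \emph{first} and a \emph{last} point.

\begin{defi}
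Let $H\subset G$ be a quasiconvex subgroup, and let $(C_G,f_G)$ and $(C_H,f_H)$ be Peano circles of $G$ and $H$. A \emph{collapse} is a monotone $H$-equivariant map $h\colon C_G\to C_H$ such that $f_G(x)=f_H(h(x))$ for every $x$ which is not in the interior of a fiber of $h$.
\end{defi}

In other words, the curve $f_G$ is obtained by inserting loops in the curve $f_H$. A composition of collapses is a collapse: if $h'\circ h$ is not locally constant at $x$, then $h$ is not locally constant at $x$, and $h'$ is not locally constant at $h(x)$.

\section{Gluing Peano circles along a tree}

\subsection{Statement}
Let $G$ be a hyperbolic group acting cocompactly on a bipartite tree $T$, and preserving the two classes of vertices, which we call \emph{pieces} and \emph{joints}. We denote by $G_\sigma$ the stabilizer of a vertex $\sigma$ and by $\La_\sigma$ its limit set. We assume that:
\begin{enumerate}
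\item[(H1)] every $G_\sigma$ is quasiconvex, and the stabilizers of two distinct joints have trivial intersection;
\item[(H2)] each joint has finitely many neighbors, and these are totally ordered in a $G$-invariant way;
\item[(H3)] each $G_\sigma$ has a Peano circle $(C_\sigma,f_\sigma)$, and for each piece $v$ adjacent to a joint $j$ there is a collapse $h_{vj}\colon C_v\to C_j$. These data are $G$-equivariant, orientations included.
\end{enumerate}
Note that (H2) implies $G_j\subset G_v$ when $v$ is adjacent to $j$.

Given a subtree $U\subset T$, let $C_U$ be the set of points $x=(x_\sigma)$ of $\prod_{\sigma\in U}C_\sigma$ satisfying the two following rules:
\begin{itemize}
\item $h_{vj}(x_v)=x_j$ for every edge $(v,j)$ of $U$;
\item if $v<w$ are neighbors in $U$ of a joint $j$, then $x_v$ is the last point of $h_{vj}^{-1}(x_j)$, or $x_w$ is the first point of $h_{wj}^{-1}(x_j)$.
\end{itemize}
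The second rule says that the loops attached at a point of $C_j$ are traveled one after the other. A vertex $\sigma\in U$ is \emph{active} at $x\in C_U$ if the coordinate map $C_U\to C_\sigma$ is not constant in any neighborhood of $x$.

\begin{theo}\label{t.tree}
For every subtree $U$, the space $C_U$ is a circle, and there is a unique continuous map $f_U\colon C_U\to\partial G$ such that $f_U(x)=f_\sigma(x_\sigma)$ whenever $\sigma$ is active at $x$.

Furthermore, $(C_T,f_T)$ is a Peano circle of $G$. If a quasiconvex subgroup $H$ preserves $U$ and contains the stabilizers of its vertices, then $(C_U,f_U)$ is a Peano circle of $H$ and the projection $C_T\to C_U$ is a collapse.
\end{theo}

\subsection{The circle}
We say that $x_v$ is \emph{$j$-interior} if it lies in the interior of a fiber of $h_{vj}$. If it is not $j$-interior, then $f_v(x_v)=f_j(x_j)\in\La_j$. The sets $\La_j$ are pairwise disjoint by (H1). Hence:
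\begin{equation}\label{e.one}
\mbox{$x_v$ is $j$-interior for all joints $j$ adjacent to $v$ except at most one.}
\end{equation}

Let $\tilde C_\sigma\simeq\RR$ be the universal cover of $C_\sigma$, and choose a lift of each $h_{vj}$. The same two rules define a closed subset $\tilde C_U$ of $\prod\tilde C_\sigma$, invariant by the diagonal unit translation. As $U$ is a tree, a point of $C_U$ has a unique lift once one coordinate has been lifted. So $C_U=\tilde C_U/\ZZ$. The next lemma holds in both $C_U$ and $\tilde C_U$.

\begin{lemm}\label{l.beyond}
Among the points $x$ for which $x_v$ is $j$-interior, the coordinates at the vertices separated from $v$ by $j$ depend only on $x_j$. In particular they are locally constant.
\end{lemm}
\begin{proof}
Let $w\neq v$ be a neighbor of $j$. By the second rule, $x_w$ is the first point of the fiber over $x_j$ if $v<w$, and the last one if $w<v$. So $x_w$ is determined by $x_j$ and is not $j$-interior. By (\ref{e.one}) it is interior for all the other joints adjacent to $w$, and we conclude by induction on the distance to $v$.
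\end{proof}

\begin{lemm}\label{l.onto}
If $U'\subset U$, the projection $\tilde C_U\to\tilde C_{U'}$ is onto.
\end{lemm}
\begin{proof}
We extend a point of $\tilde C_{U'}$ one vertex at a time. At a new joint, the coordinate is given by the first rule. Consider now a new piece $w$, adjacent to an old joint $j$. If some old neighbor $u>w$ of $j$ is not at the first point of its fiber, we take for $x_w$ the last point of the fiber over $x_j$. The second rule holds, because all the old neighbors smaller than $u$ are at their last point. Otherwise we take for $x_w$ the first point, and the rule holds again.
\end{proof}

\begin{lemm}\label{l.total}
The product order is a total order on $\tilde C_U$.
\end{lemm}
\begin{proof}
Assume that $x_v<y_v$ and $x_w>y_w$, and choose such vertices $v,w$ at minimal distance. Then $x$ and $y$ agree at the intermediate vertices. Both $v$ and $w$ are pieces, because a strict inequality at a joint implies the same inequality at its neighbors. Let $v,j,u$ be the first three vertices of the path from $v$ to $w$.

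In the fiber over $x_j=y_j$, the point $x_v$ is not the last one and $y_v$ is not the first one. By the second rule, $x_u$ is first in its fiber if $v<u$, and $y_u$ is last in its fiber if $u<v$. In both cases $x_u\leq y_u$, so $u\neq w$. Hence $x_u=y_u$, and this point is not $j$-interior. It is therefore interior for the next joint of the path. Lemma~\ref{l.beyond} gives $x_w=y_w$, which is a contradiction.
\end{proof}

By Lemmas~\ref{l.onto} and~\ref{l.total}, the coordinates are non-decreasing surjections from the totally ordered set $\tilde C_U$ to lines, and they separate points. Thus the order is dense and defines the product topology. The space $\tilde C_U$ is separable, has no extremity, and its closed intervals are compact. So it is a line, and $C_U$ is an oriented circle. All the projections $C_U\to C_{U'}$ are monotone.

\subsection{The map to the boundary}

\begin{lemm}\label{l.active}
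The point $f_\sigma(x_\sigma)$ is the same for all the vertices $\sigma$ active at $x$.
\end{lemm}
\begin{proof}
If a joint $j$ is active, each neighbor $v\in U$ is active and $x_v$ is not $j$-interior, so $f_v(x_v)=f_j(x_j)$. It remains to compare two active pieces $v\neq w$. There is no piece between them: by (\ref{e.one}) and Lemma~\ref{l.beyond}, such a piece would make $v$ or $w$ inactive. So they are adjacent to a common joint $j$. By Lemma~\ref{l.beyond} again, neither $x_v$ nor $x_w$ is $j$-interior. Hence $f_v(x_v)=f_j(x_j)=f_w(x_w)$.
\end{proof}

Fix a piece $v_0$. For a joint $j$, let $Z_j$ be the union of $\La_j$ and of the $\La_\sigma$ for the vertices $\sigma$ separated from $v_0$ by $j$.

\begin{lemm}\label{l.small}
For every $\varepsilon>0$, only finitely many joints satisfy $\diam Z_j\geq\varepsilon$.
\end{lemm}
\begin{proof}
The joints $j$ correspond to the left cosets $Y_j$ of finitely many quasiconvex subgroups. So the $Y_j$ are uniformly quasiconvex, and only finitely many of them meet a given ball. As in any tree of spaces, a geodesic ray from $1$ to a point of $Z_j$ passes within a uniformly bounded distance of $Y_j$. It follows that the Gromov product of two points of $Z_j$ is at least $d(1,Y_j)$ minus a constant.
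\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.tree}]
The points having an active vertex are dense in $C_U$, since some coordinate is non-constant on any given arc. This proves the uniqueness of $f_U$.

If $U$ is finite, every point has an active vertex, and the set where a given vertex is active is closed. So Lemma~\ref{l.active} defines a continuous map $f_U$.

If $U$ is infinite, choose $v_0\in U$. Consider the finite subtrees $\tau\subset U$ which contain $v_0$ and which contain, with each of their joints, all its neighbors in $U$. Let $\tau\subset\tau'$ be two of them, such that $\tau$ contains all the joints of $U$ with $\diam Z_j\geq\varepsilon$. Let $\pi\colon C_{\tau'}\to C_\tau$ be the projection. We claim that
$$d(f_{\tau'}(x),f_\tau(\pi(x)))\leq\varepsilon\quad\mbox{for every }x\in C_{\tau'}.$$
If $x$ is not in the interior of a fiber of $\pi$, some vertex of $\tau$ is active at $x$, hence at $\pi(x)$, and the two points are equal. Now let $J$ be a non-degenerate fiber. No vertex of $\tau$ is active in its interior, so the connected set $f_{\tau'}(J)$ lies in the finite union of the $\La_\sigma$, $\sigma\in\tau'\setminus\tau$. Each component of $U\setminus\tau$ starts with a joint. By (H1), vertices in distinct components have disjoint limit sets. Thus $f_{\tau'}(J)$ lies in a single $Z_j$, with $j\in U\setminus\tau$. As $f_{\tau'}=f_\tau\circ\pi$ at the extremities of $J$, the claim follows.

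Therefore the maps $f_\tau$, composed with the projections $C_U\to C_\tau$, converge uniformly as $\tau$ exhausts $U$. Their limit is the announced map $f_U$.

The construction is canonical, so $f_T$ is $G$-equivariant. For $H$ as in the statement, $f_U$ is $H$-equivariant and takes its values in $\La_H$. Finally, let $\pi\colon C_T\to C_U$ be the projection. One has $f_T=f_U\circ\pi$ at the points where a vertex of $U$ is active. These points are dense in the set where $\pi$ is not locally constant, so $\pi$ is a collapse.
\end{proof}

\section{A fibered $3$-manifold and its walls}\label{s.three}

\subsection{A branched cover of the $3$-torus}
The following example goes back to Thurston; compare \cite{Br}. Let $L\subset\RR^3$ be the union of the translates by $(2\ZZ)^3$ of the three lines
$$\{(t,0,1)\},\qquad\{(1,t,0)\},\qquad\{(0,1,t)\},\qquad t\in\RR.$$
These translates are pairwise disjoint. In $\TT^3=\RR^3/(4\ZZ)^3$ they give four circles in each coordinate direction. The torus $\TT^2$ has a double cover branched at four given points, so $\TT^3$ has a double cover branched along the four circles of a given direction. Let $N_0$ be a component of the fiber product of these three covers. It is a closed oriented $3$-manifold, with a locally CAT(0) metric which is flat except for a cone angle $4\pi$ over $L$.

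\begin{lemm}
The group $\pi_1(N_0)$ is hyperbolic.
\end{lemm}
\begin{proof}
By the flat plane theorem \cite{BH}, it is enough to show that $\tilde N_0$ contains no flat plane $F$.

The link of a singular point is the suspension of a circle of length $4\pi$. A geodesic of length $2\pi$ avoiding its poles turns by an angle $2\pi$ only, and does not close up. So an isometrically embedded circle of length $2\pi$ in the link contains both poles. It follows that $F$ contains every singular line that it meets, and these lines are parallel in $F$.

The plane $F$ contains at least one singular line, since every affine plane of $\RR^3$ meets $L$. By symmetry, assume that this line lies over $\{(t,0,1)\}$. It bounds in $F$ an open strip or half-plane without singular points, which we take maximal. Its projection in $\RR^3$ is $\RR\times s$, where $s$ is an open ray starting at $(0,1)$, or an open segment from $(0,1)$ to another point of $(0,1)+(2\ZZ)^2$. In both cases $s$ meets the boundary of the square $[-1,1]\times[0,2]$. But $\RR\times\{a\}$ meets $L$ for every point $a$ of this boundary, which is a contradiction.
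\end{proof}

A flat cone of angle $4\pi$ can be smoothed, in an arbitrarily small neighborhood of its vertex, into a surface of non-positive curvature: use a metric $dr^2+\rho(r)^2d\theta^2$ where $\rho$ is convex and its slope goes from $1$ to $2$. We do so in the $\frac1{10}$-neighborhood of the singular circles, keeping there a product metric. From now on $N_0$ carries this smooth metric of non-positive curvature.

A \emph{wall} is a component of the preimage in $\tilde N_0$ of one of the planes of $\RR^3$ on which a coordinate is constant and belongs to $\frac12+\ZZ$. The walls form a locally finite family of totally geodesic planes, and each of them has a collar which is a Riemannian product. They cut $\tilde N_0$ into cells of bounded diameter, because a unit cube centered at an integer point meets at most one line of $L$.

The stabilizer $H_w$ of a wall $w$ is a quasiconvex subgroup, and $w/H_w$ is a closed oriented surface of genus at least $2$. Its limit set $\La_w$ is a circle, which bounds two discs in the sphere at infinity. We call them the \emph{sides} of $\La_w$.

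\begin{lemm}\label{l.transverse}
There are a fibration of $N_0$ over the circle and a vector field on $N_0$ transverse both to the fibers and to the projections of the walls.
\end{lemm}
\begin{proof}
On $\TT^3$, take the constant field $(1,1,1)$ outside the $\frac15$-neighborhood of the branching circles. Inside, interpolate by convex combination with the positive unit field parallel to the circle, keeping only the latter near the circle. This field lifts to $N_0$. Its $x$-component is positive on the tori $x\in\frac12+\ZZ$, and likewise for $y$ and $z$. The function $x+y+z \pmod 4$ has a positive derivative along it, and so defines a fibration.
\end{proof}

\subsection{The circle at infinity of the fiber}
We may assume that the fiber is connected. As $\pi_1(N_0)$ is hyperbolic, the monodromy is pseudo-Anosov, and $N_0$ also has a metric of constant curvature $-1$, by Thurston's theorem. Let $C$ be the circle at infinity of the universal cover of the fiber, that is, of the bifoliated plane of the pseudo-Anosov suspension flow. The group $\pi_1(N_0)$ acts minimally on $C$, preserving the orientation.

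By \cite{CT}, \emph{there is a continuous equivariant map $f\colon C\to\partial\pi_1(N_0)$, which takes the same value at the two ends of any leaf of the stable or unstable geodesic lamination.}

\begin{lemm}\label{l.rainbow}
For every $x\in C$ there are points $a_n,b_n\neq x$, tending to $x$ from opposite sides, such that $f(a_n)=f(b_n)$.
\end{lemm}
\begin{proof}
A stable leaf and an unstable leaf have no common end. So, for one of the two laminations, $x$ is not the end of a leaf. Its complementary regions are finite ideal polygons. Hence a geodesic ray going to $x$ crosses leaves at points tending to $x$. Both ends of these leaves tend to $x$, for otherwise they would accumulate on a leaf ending at $x$.
\end{proof}

In the terminology of \cite{Bo}, every point of $C$ is center-like for at least one of the two foliations.

\begin{prop}\label{p.wall}
For every wall $w$, there is a collapse $h_w\colon C\to\La_w$, where $\La_w$, suitably oriented and endowed with the identity map, is seen as a Peano circle of $H_w$.

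For every non-degenerate fiber $I$ of $h_w$, the set $f(I)$ is contained in exactly one of the two closed sides of $\La_w$.
\end{prop}
\begin{proof}
The flat circle bundle defined by the action on $C$ is isomorphic to the unit tangent bundle along the fibers. By Lemma~\ref{l.transverse}, its pull-back to $S=w/H_w$ is isomorphic to the unit tangent bundle of $S$. So the action of $H_w$ on $C$ has Euler number $\pm\chi(S)$. By Matsumoto's theorem \cite{Ma}, such an action is semi-conjugate to the action on the boundary of the surface group. As the latter is minimal, we get a monotone $H_w$-equivariant map $h_w\colon C\to\La_w$.

Let $K\subset C$ be the complement of the interiors of the fibers. A non-empty closed $H_w$-invariant set projects onto $\La_w$, so it contains all the one-point fibers, and these are dense in $K$. Thus $H_w$ acts minimally on $K$. Lemma~\ref{l.unique} gives $f=h_w$ on $K$, so $h_w$ is a collapse.

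Let $I$ be a non-degenerate fiber. By Lemmas~\ref{l.arcs} and~\ref{l.minimal}, the set $I\cap f^{-1}(\La_w)$ is finite. Each component of its complement in $I$ is mapped into an open side of $\La_w$. By Lemma~\ref{l.rainbow}, two consecutive components are mapped into the same side.
\end{proof}

We choose the maps $h_w$ equivariantly with respect to $w$.

\subsection{Passing to a finite cover}

\begin{lemm}\label{l.cover}
There are an integer $k$, a finite cover $N$ of $N_0$, and a partition of the set of walls into $\pi_1(N)$-invariant classes $1,\dots,q$, such that:
\begin{enumerate}
\item distinct walls of the same class are disjoint, and so are their limit sets;
\item the walls of class $i$ project onto an embedded surface $S_i\subset N$, possibly disconnected, which is the common boundary of two submanifolds $N^+$ and $N^-$ with $N=N^+\cup_{S_i}N^-$;
\item a non-trivial element of $\pi_1(N)$ preserves at most $k$ walls;
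\item any two distinct points at infinity lie in opposite open sides of $\La_w$ for walls $w$ in at least $2k+1$ classes.
\end{enumerate}
\end{lemm}
\begin{proof}
By hyperbolicity there is $R_0$ such that a ray ending in $\La_w$ eventually stays within $R_0$ of $w$. So there is a bound $k$ on the number of circles $\La_w$ through a given point. This gives item 3. It also shows that two walls with a common point at infinity are at distance at most $2R_0$.

The cells are bounded, and a geodesic crosses a given wall at most once. So there is $R\geq2R_0$ such that every geodesic segment of length $R$ crosses transversely at least $4k+1$ walls. Take such a segment in a complete geodesic. At most $2k$ of these walls contain an end of the geodesic in their limit set, and the others separate the two ends.

Quasiconvex subgroups of $\pi_1(N_0)$ are intersections of finite index subgroups \cite{Ag}. For a wall $w$, the elements $g\notin H_w$ with $d(w,gw)\leq R$ form finitely many double cosets of $H_w$. Hence some finite index subgroup containing $H_w$ avoids all of them. As there are finitely many orbits of walls, we get a finite index normal subgroup $G_1$ such that two distinct walls at distance at most $R$ are never in the same $G_1$-orbit.

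We define the classes as the $G_1$-orbits; then items 1 and 4 hold. Each class projects onto an embedded two-sided surface in $\tilde N_0/G_1$. Let $N$ be the cover associated with the kernel of $G_1\to H_1(G_1,\ZZ/2\ZZ)$. The preimages of these surfaces in $N$ are null-homologous modulo $2$, which gives item 2.
\end{proof}

Until the end of Section~\ref{s.four} we write $G=\pi_1(N)$. The pair $(C,f)$ is a minimal Peano circle of $G$, since $G$ contains a finite index subgroup of the group of the fiber.

\subsection{Cutting the circle along a class of walls}
Let $T_i$ be the tree whose joints are the walls of class $i$ and whose pieces are the closures of the components of their complement. Each piece has a sign, according to item 2 above. At each joint we order the two neighbors by their sign. Then (H1) and (H2) hold.

Let $P$ be a piece and $w$ a wall in its boundary. A non-degenerate fiber of $h_w$ is \emph{outer} for $P$ if its image by $f$ lies in the side of $\La_w$ opposite to $P$. For distinct boundary walls of $P$ these closed sides are disjoint. So all the outer fibers for $P$ are pairwise disjoint, and collapsing each of them to a point gives a circle $C_P$.

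A point which is in the interior of no outer fiber is mapped by $f$ into the limit set of $P$, by Proposition~\ref{p.wall}. The two extremities of an outer fiber have the same image. Thus $f$ induces a map $f_P$, and $(C_P,f_P)$ is a Peano circle of the stabilizer of $P$.

If $w'\neq w$ is another boundary wall of $P$, the image by $f$ of an outer fiber of $h_{w'}$ misses $\La_w$, so $h_w$ is constant on this fiber. Hence $h_w$ factors through a map $h_{Pw}\colon C_P\to\La_w$, which is again a collapse. This provides the data (H3).

\begin{lemm}\label{l.recover}
The Peano circle $(C_{T_i},f_{T_i})$ is isomorphic to $(C,f)$. It does not depend on the orders chosen at the joints.
\end{lemm}
\begin{proof}
A non-degenerate fiber of $h_w$ is outer for one of the two pieces adjacent to $w$. So, over any point of $\La_w$, at least one of the two fibers is reduced to a point, and the second rule is always satisfied. Thus the maps $C\to C_P$ and $h_w$ define a monotone equivariant map $\Psi\colon C\to C_{T_i}$. The interiors of its fibers form an invariant open set, which is empty by minimality. So $\Psi$ is a homeomorphism, and $f_{T_i}\circ\Psi=f$ by Lemma~\ref{l.unique}.
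\end{proof}

\section{The $4$-manifold: proof of Theorem~\ref{t.peano}}\label{s.four}

\subsection{Slabs}
Fix a class $i$ and write $N=N^+\cup_{S_i}N^-$. Take two copies $N^+_1,N^+_2$ of $N^+$ and two copies $N^-_1,N^-_2$ of $N^-$, called \emph{pages}, and glue the four of them along $S_i$. For each $(a,b)\in\{1,2\}^2$, attach a copy of $N\times[0,1]$ by identifying $N\times\{0\}$ with $N^+_a\cup N^-_b$.

The result is the \emph{slab} $W_i$. It is a double cover of $N\times[-1,1]$ branched along $S_i\times\{0\}$, so that
$$\chi(W_i)=-\chi(S_i)>0.$$
Its four boundary components are called \emph{sheets}. The natural projection $p\colon W_i\to N$ identifies each sheet with $N$. We say that the sheet $(a,b)$ is \emph{adjacent} to the pages $N^+_a$ and $N^-_b$.

As $S_i$ has a product collar, a neighborhood of the branching surface is the product of $S_i$ by a flat cone of angle $4\pi$. Smoothing this cone as before, we get a metric of non-positive curvature on $W_i$ which is a product near the boundary.

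The slab retracts onto the union of its pages. So $\pi_1(W_i)$ acts on a tree $\hat T_i$, whose pieces are the components of the lifts of the pages and whose joints, of valence $4$, are the components of the lift of $S_i$. The projection $p$ induces a map $\hat T_i\to T_i$. It is bijective on the set of joints adjacent to a given piece, and it induces isomorphisms between vertex stabilizers. By item 1 of Lemma~\ref{l.cover}, no non-trivial element fixes two joints of $\hat T_i$. The Bestvina--Feighn theorem shows that $\pi_1(W_i)$ is hyperbolic and that (H1) holds.

Each lifted sheet defines a subtree of $\hat T_i$, which is mapped isomorphically onto $T_i$.

\subsection{Annuli crossing a slab}
The \emph{type} of an element $g\in G\setminus\{1\}$ is the map $t_g\colon\{1,\dots,q\}\to\{\times,\parallel,+,-\}$ defined as follows:
\begin{itemize}
\item $t_g(i)=\times$ if $g$ fixes no vertex of $T_i$;
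\item $t_g(i)=\ \parallel$ if $g$ fixes a joint of $T_i$;
\item otherwise $g$ fixes a unique piece of $T_i$, and $t_g(i)$ is its sign.
\end{itemize}
If a wall of class $i$ separates the two fixed points of $g$ at infinity, then $t_g(i)=\times$. So, by Lemma~\ref{l.cover}, every type $t$ satisfies
\begin{equation}\label{e.type}
\#\,t^{-1}(\times)\geq2k+1\quad\mbox{and}\quad\#\,t^{-1}(\parallel)\leq k.
\end{equation}

A pair of distinct sheets of $W_i$ is \emph{open for the type $t$} if $t(i)=\ \parallel$, or if $t(i)$ is a sign and the two sheets are adjacent to a common page of this sign.

\begin{lemm}\label{l.annulus}
Let $g\in\pi_1(W_i)\setminus\{1\}$ preserve two distinct lifted sheets. Then they project onto distinct sheets of $W_i$, which form an open pair for the type of $p_*(g)$.
\end{lemm}
\begin{proof}
Note that $p_*(g)\neq1$, as $p_*$ is injective on the stabilizer of a lifted sheet. Let $U,U'\subset\hat T_i$ be the subtrees of the two lifted sheets. Each of them contains all the joints adjacent to its pieces. If they were disjoint, $g$ would fix the two extremities of the path joining them, which are distinct joints. So they share a joint.

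Around this joint the two lifted sheets occupy distinct quadrants, hence they project onto distinct sheets. If these quadrants are opposite, $U\cap U'$ is reduced to the joint, and $g$ fixes it. Otherwise the two lifted sheets lie on the two sides of a common piece, and they diverge at each joint of this piece. Then $U\cap U'$ consists of this piece and its joints, and $g$ fixes the piece. In both cases the pair is open.
\end{proof}

\subsection{Gluing slabs at random}
Let $\Ga$ be a finite connected $4$-valent graph. A \emph{decoration} of $\Ga$ assigns to each vertex a class $i$ and a bijection between the four edges at this vertex and the four sheets of $W_i$. Take the corresponding slab for each vertex and, for each edge, glue the two corresponding sheets by the identity of $N$. We get a closed $4$-manifold $M$ of non-positive curvature, with a projection $p\colon M\to N$.

A non-backtracking path of $\Ga$ is \emph{open} if there is a type $t$ such that, at each interior vertex of the path, its two edges give a pair of sheets which is open for $t$.

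\begin{prop}\label{p.random}
There is $\ell$ such that every graph $\Ga$ as above, of girth larger than $\ell$, has a decoration without open paths of $\ell+1$ edges.
\end{prop}
\begin{proof}
Choose the classes and the bijections uniformly and independently at all the vertices. Fix a type $t$, a vertex, and two edges at this vertex. Given the class $i$, the corresponding pair is open for $t$ with probability $0$ if $t(i)=\times$, with probability $1$ if $t(i)=\ \parallel$, and with probability $\frac26$ if $t(i)$ is a sign. By (\ref{e.type}), it is open with probability
$$\frac13+\frac{2\,\#t^{-1}(\parallel)-\#t^{-1}(\times)}{3q}\ \leq\ \frac13\Big(1-\frac1q\Big).$$
A non-backtracking path of $\ell+1$ edges has $\ell$ distinct interior vertices, and there are at most $4^q$ types. So it is open with probability at most
$$p_\ell=4^q\,3^{-\ell}\Big(1-\frac1q\Big)^\ell.$$
This event depends only on the choices made at its interior vertices. The number of paths sharing an interior vertex with the given one, including itself, is at most $d_\ell=4\ell^23^\ell$.

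For $\ell$ large one has $e\,p_\ell\,d_\ell\leq1$. Under this condition the Lov\'asz local lemma \cite[Chapter 5]{AS} asserts that, with positive probability, none of these events occurs.
\end{proof}

There are $4$-valent graphs of arbitrarily large girth, for instance suitable finite covers of the wedge of two circles. We fix $\Ga$ and a decoration given by Proposition~\ref{p.random}, and we consider the associated manifold $M$.

\begin{coro}\label{c.hyperbolic}
The group $\pi_1(M)$ is hyperbolic. Two distinct lifts in $\tilde M$ of the same sheet have stabilizers with trivial intersection.
\end{coro}
\begin{proof}
Consider the tree dual to the lifted sheets in $\tilde M$. By Lemma~\ref{l.annulus}, a path fixed by $g\neq1$ projects onto a non-backtracking path of $\Ga$, open for the type of $p_*(g)$. So it has at most $\ell$ edges, and the action is acylindrical. The sheets are totally geodesic, so their groups are quasiconvex in those of the slabs, and the Bestvina--Feighn theorem applies.

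As the girth is larger than $\ell$, the projection of a fixed path cannot use twice the same edge. This is the second assertion.
\end{proof}

\subsection{The Peano circle of $M$}
The projection $p$ identifies the stabilizer of every lifted sheet with $G$. So $(C,f)$ is a Peano circle of each of these stabilizers, in an equivariant way.

Let $Y$ be a component of the manifold obtained by performing the gluings along some of the edges of $\Ga$ only. Its universal cover is convex in $\tilde M$, so $\pi_1(Y)$ is a quasiconvex subgroup of $\pi_1(M)$. We say that $Y$ is \emph{good} if $\pi_1(Y)$ has a Peano circle which admits a collapse onto $(C,f)$ for every boundary sheet of $Y$.

\begin{lemm}\label{l.good}
Every slab is good.
\end{lemm}
\begin{proof}
Pull back the data (H3) by the map $\hat T_i\to T_i$, and order the neighbors of each joint by $N^+_1<N^+_2<N^-_1<N^-_2$. Theorem~\ref{t.tree} gives a Peano circle of $\pi_1(W_i)$, which collapses onto $C_U$ for the subtree $U$ of any lifted sheet. As $U$ is mapped isomorphically onto $T_i$, Lemma~\ref{l.recover} identifies $(C_U,f_U)$ with $(C,f)$.
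\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.peano}]
We perform the gluings one edge at a time, and we check that all the components remain good. Let $Y$ be the component created by gluing along a sheet. Its fundamental group acts on the tree whose joints are the lifts of this sheet and whose pieces are the components of their complement in $\tilde Y$.

Hypothesis (H1) follows from Corollary~\ref{c.hyperbolic}. A transverse orientation of the sheet gives (H2). Hypothesis (H3) holds because the previous components are good. So Theorem~\ref{t.tree} provides a Peano circle of $\pi_1(Y)$ which collapses onto the circle of each piece. Composing with the collapses associated with the remaining boundary sheets, we see that $Y$ is good.

After the last step, $\pi_1(M)$ has a Peano circle, hence a minimal one by Lemma~\ref{l.minimal}. The boundary of $\pi_1(M)$ is the visual sphere $\SS^3$ of $\tilde M$. Finally, $\chi(M)$ is the sum of the Euler characteristics of the slabs. So it is at least the number of vertices of $\Ga$, which can be taken arbitrarily large.
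\end{proof}

\section{From Peano circles to Anosov flows: ending the proof of Theorem~\ref{t.main}}

In this section $M$ and $(C,f)$ are as in Theorem~\ref{t.flow}. We write $G=\pi_1(M)$ and $X=\tilde M$, and we fix $o\in X$. For $\xi\in\partial X=\partial G$, let $b_\xi$ be the Busemann function vanishing at $o$ and decreasing towards $\xi$. It is convex and of class $C^2$, and its first two derivatives depend continuously on $(x,\xi)$; see \cite{HI}.

We denote by $\varphi^t_\xi$ the flow of $-\nabla b_\xi$. Its orbits are the geodesics ending at $\xi$. As $X$ may contain flat strips, they need not converge to each other, and our first task is to correct this.

\subsection{Contracting the flat strips}
A \emph{family of fields} is a $G$-equivariant family $(V_\xi)_{\xi\in\partial X}$ of $C^1$ vector fields on $X$, such that $V_\xi(x)$ and $\nabla V_\xi(x)$ are continuous in $(x,\xi)$. A unit vector $u\in T_xX$ is \emph{neutral} for $\xi$ if it is orthogonal to $\nabla b_\xi$ and $\|D\varphi^t_\xi(u)\|=1$ for every $t\in\RR$.

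\begin{lemm}\label{l.V}
There is a family of fields $V$ such that $\langle\nabla_uV_\xi,u\rangle\leq-\frac12$ for every vector $u$ which is neutral for $\xi$.
\end{lemm}
\begin{proof}
Let $D$ be the diameter of $M$. The two ends of a geodesic are distinct. So, by compactness, there are $\theta_0\in(0,\pi)$ and $T_0>D+1$ such that the angle at $o$ satisfies
$$\angle_o(\xi,\varphi^{-T}_\xi(x))\geq\theta_0\quad\mbox{whenever }d(o,x)\leq D\mbox{ and }T\geq T_0.$$
Choose smooth functions $\alpha,\beta$ with values in $[0,1]$, such that $\alpha=0$ on $[0,\theta_0/2]$, $\alpha=1$ on $[\theta_0,\pi]$, $\beta=1$ on $[-D,D]$, and $\beta=0$ outside $[-D-1,D+1]$. For $T\geq T_0$ define
$$\kappa(x,\xi)=\beta(b_\xi(x))\cdot\alpha\big(\angle_o(\xi,\varphi^{-T}_\xi(x))\big).$$
Where $|b_\xi(x)|\leq D+1$, the point $z=\varphi^{-T}_\xi(x)$ satisfies $d(o,z)\geq T-D-1>0$. So $\kappa$ is well defined and is $C^1$ in $x$, continuously in $\xi$. It has the three following properties.
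\begin{itemize}
\item $\kappa(x,\xi)=1$ if $d(o,x)\leq D$.
\item There is $R$, independent of $T$, such that $\kappa(x,\xi)=0$ if $d(o,x)\geq R$. Indeed, assume $\kappa(x,\xi)\neq0$. The ray from $z$ to $\xi$ is seen from $o$ under an angle at least $\theta_0/2$. As $X$ is Gromov hyperbolic and non-positively curved, this ray contains a point $x'$ at a bounded distance from $o$. It also contains $x$, and $d(x,x')=|b_\xi(x)-b_\xi(x')|$ is bounded.
\item If $u$ is neutral for $\xi$, then $|d_x\kappa(u)|\leq\|\alpha'\|_\infty/(T-D-1)$. Indeed $db_\xi(u)=0$ and $\|D\varphi^{-T}_\xi(u)\|=1$, and the derivative at $z$ of the radial projection onto the unit sphere of $T_oX$ has norm at most $1/d(o,z)$.
\end{itemize}
For $g\in G$ put $\kappa_g(x,\xi)=\kappa(g^{-1}x,g^{-1}\xi)$ and $r_g(x)=\frac12d(x,go)^2$. Then
$$V_\xi=-\sum_{g\in G}\kappa_g(\cdot,\xi)\,\nabla r_g$$
is a family of fields. One has $\sum\kappa_g\geq1$, and $\Hess r_g(u,u)\geq1$ for every unit vector $u$. Let $m$ bound the number of points of $Go$ in a closed ball of radius $R$. For $u$ neutral we get
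$$\langle\nabla_uV_\xi,u\rangle\leq-1+\frac{mR\,\|\alpha'\|_\infty}{T-D-1},$$
and it remains to choose $T$ large.
\end{proof}

Recall that the \emph{linear Poincar\'e flow} $P^t$ of a non-singular vector field $Z$ is the action of the derivative of its flow on the quotient of the tangent bundle by $\RR Z$, which we identify with $Z^\perp$. If $u_t=P^tu/\|P^tu\|$, then
\begin{equation}\label{e.growth}
\frac d{dt}\log\|P^tu\|=\langle\nabla_{u_t}Z,u_t\rangle.
\end{equation}

\begin{prop}\label{p.contract}
For every small enough $\varepsilon>0$, the linear Poincar\'e flows of the fields $Z^\varepsilon_\xi=-\nabla b_\xi+\varepsilon V_\xi$ are exponentially contracting, uniformly in $(x,\xi)$.
\end{prop}
\begin{proof}
Let $\cU$ be the quotient by $G$ of the space of triples $(x,\xi,u)$, where $u\in T_xX$ is a unit vector. It is compact. Let $\cU_\varepsilon\subset\cU$ be defined by $u\perp Z^\varepsilon_\xi(x)$. The normalized linear Poincar\'e flow acts on $\cU_\varepsilon$, continuously with respect to $\varepsilon\geq0$.

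Assume that the conclusion fails for a sequence $\varepsilon_n\to0$. Then for every $n$ and every $t>0$ there is a point of $\cU_{\varepsilon_n}$ with $\|P^tu\|\geq1$. Averaging along these orbit segments and using (\ref{e.growth}), we get an invariant probability measure $m_n$ on $\cU_{\varepsilon_n}$ such that $\int\langle\nabla_uZ^{\varepsilon_n}_\xi,u\rangle\,dm_n\geq0$. In other words,
$$0\leq\int\Hess b_\xi(u,u)\,dm_n\leq\varepsilon_n\int\langle\nabla_uV_\xi,u\rangle\,dm_n.$$
An accumulation point $m$ of the $m_n$ is an invariant probability measure on $\cU_0$, and it satisfies
$$\int\Hess b_\xi(u,u)\,dm=0\quad\mbox{and}\quad\int\langle\nabla_uV_\xi,u\rangle\,dm\geq0.$$
So $\Hess b_\xi(u,u)$ vanishes on the support of $m$. This support is invariant, hence it consists of neutral vectors, by (\ref{e.growth}). The second integral now contradicts Lemma~\ref{l.V}.
\end{proof}

We fix $Z=Z^\varepsilon$ as above, with $\varepsilon$ so small that $db_\xi(Z_\xi)\leq-\frac34$.

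\subsection{An expanding coordinate on the circle}

\begin{lemm}\label{l.measure}
There are $\delta>0$ and finite measures $(\nu_x)_{x\in X}$ on $C$, without atoms and of full support, such that $g_*\nu_x=\nu_{gx}$ and
$$\frac{d\nu_x}{d\nu_o}(\theta)=e^{-\delta b_{f(\theta)}(x)}.$$
\end{lemm}
\begin{proof}
Let $\delta>0$ be the exponential growth rate of the orbit $Go$. Patterson's construction (see \cite{Kn} for non-positive curvature) gives non-zero finite measures $\mu_x$ on $\partial X$ such that $g_*\mu_x=\mu_{gx}$ and $d\mu_x/d\mu_o(\xi)=e^{-\delta b_\xi(x)}$. Their total masses are bounded, by cocompactness. So they have no atom: the $\mu_x$-mass of an atom $\xi$ would tend to infinity as $x$ goes to $\xi$ along a ray.

By Lemma~\ref{l.minimal} the fibers of $f$ have bounded cardinality. For a Borel set $A\subset C$ we put
$$\nu_x(A)=\int_{\partial X}\#\big(A\cap f^{-1}(\xi)\big)\,d\mu_x(\xi);$$
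the integrand is a Borel function, by the Lusin--Novikov theorem. These measures are finite, non-zero and without atoms, and they satisfy the two announced formulas. Their common support is invariant, so it is the whole of $C$.
\end{proof}

We parametrize $C$ by $\nu_o$. Then $g\in G$ acts as a $C^1$ diffeomorphism, with derivative $e^{-\delta b_{f(\theta)}(g^{-1}o)}$. So $E=(X\times C)/G$ is a closed $C^1$ manifold, and the sets $X\times\{\theta\}$ define a $C^1$ foliation $\cF$ of $E$. The formula
\begin{equation}\label{e.norm}
\|\partial_\theta\|_{(x,\theta)}=e^{-\delta b_{f(\theta)}(x)}
\end{equation}
is $G$-invariant, and defines a continuous norm on $TE/T\cF$.

\subsection{Proof of Theorem~\ref{t.flow}}
The field $(x,\theta)\mapsto Z_{f(\theta)}(x)$ induces a vector field on $E$ tangent to $\cF$. It is continuous, and so is its derivative along the leaves. Using a finite partition of unity, and convolution in $\theta$ in the product charts, we approximate it by a field $Z'$ which is tangent to $\cF$ and of class $C^1$ in these charts. The approximation is uniform for the field and for its derivative along the leaves. The field $Z'$ generates a $C^1$ flow. If the approximation is close enough, then:
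\begin{itemize}
\item the linear Poincar\'e flow of $Z'$ contracts $T\cF/\RR Z'$ exponentially. This follows from Proposition~\ref{p.contract}, since uniform contraction can be checked at one finite time;
\item it expands the line bundle $TE/T\cF$ by at least $e^{\delta t/2}$. This follows from (\ref{e.norm}), since the lifted flow preserves $\theta$ and satisfies $db_{f(\theta)}(Z')\leq-\frac12$.
\end{itemize}
The usual graph transform provides an invariant line field in $TE/\RR Z'$ complementary to $T\cF/\RR Z'$, and this line field is expanded. So the linear Poincar\'e flow is hyperbolic, with stable dimension $n-1$ and unstable dimension $1$.

Endow $E$ with a $C^\infty$ structure compatible with its $C^1$ structure. By Hart's theorem \cite{Ha}, every $C^1$ flow on $E$ is $C^1$-conjugate to the flow of a $C^1$ vector field. We get a non-singular $C^1$ vector field on $E$ whose linear Poincar\'e flow is hyperbolic, and such a field is Anosov \cite{Do}. The Anosov property is open in the $C^1$ topology, so any close enough $C^\infty$ vector field is Anosov, with the same stable and unstable dimensions. \qed

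\subsection{Proof of Theorem~\ref{t.main}}
Apply Theorem~\ref{t.flow} to a manifold $M$ given by Theorem~\ref{t.peano}. We get a $C^\infty$ Anosov flow with $\dim E^u=1$ on a closed $5$-manifold $E$, which is an oriented circle bundle over $M$.

By the Franks--Newhouse theorem \cite{Fra,Ne}, codimension one Anosov diffeomorphisms exist only on tori. So a manifold carrying a codimension one suspension has a solvable fundamental group. But $\pi_1(E)$ maps onto the non-elementary hyperbolic group $\pi_1(M)$. Thus the flow is not orbit equivalent to a suspension.

Finally, $\pi_1(M)$ is the quotient of $\pi_1(E)$ by its center, and $M$ is aspherical. So $\pi_1(E)$ determines $\chi(M)$, which takes infinitely many values. \qed

\begin{rema}
The pull-back of $TM$ to $E$ has a non-vanishing section, namely $Z'$, whereas $\chi(M)\neq0$. Hence these circle bundles are non-trivial, even over finite covers of $M$. In dimension $4$, by contrast, \cite{FMP} contains examples on products.
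\end{rema}

\begin{thebibliography}{GMRS}
\footnotesize
\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning. Doc. Math. 18 (2013).
\bibitem[AS]{AS} N. Alon, J. Spencer, \emph{The probabilistic method}. Wiley.
\bibitem[BF]{BF} M. Bestvina, M. Feighn, \emph{A combination theorem for negatively curved groups}. J. Differential Geom. 35 (1992).
\bibitem[Bo]{Bo} C. Bonatti, \emph{Action on the circle at infinity of foliations of $\RR^2$}. arXiv:2301.04530.
\bibitem[Br]{Br} N. Brady, \emph{Branched coverings of cubical complexes and subgroups of hyperbolic groups}. J. London Math. Soc. 60 (1999).
\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}. Springer, 1999.
\bibitem[CL]{CL} D. Calegari, I. Loukidou, \emph{CaTherine wheels}. arXiv:2604.24619.
\bibitem[CT]{CT} J. Cannon, W. Thurston, \emph{Group invariant Peano curves}. Geom. Topol. 11 (2007).
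\bibitem[CG]{CG} A. Clay, T. Ghaswala, \emph{Free products of circularly ordered groups with amalgamated subgroup}. J. London Math. Soc. 100 (2019).
\bibitem[Do]{Do} C. Doering, \emph{Persistently transitive vector fields on three-dimensional manifolds}. Pitman Res. Notes Math. Ser. 160 (1987).
\bibitem[Fe1]{Fe1} S. Fenley, \emph{Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry}. Geom. Topol. 16 (2012).
\bibitem[Fe2]{Fe2} S. Fenley, \emph{Quasigeodesic pseudo-Anosov flows in hyperbolic 3-manifolds and connections with large scale geometry}. Adv. Math. 303 (2016).
\bibitem[FMP]{FMP} S. Fenley, K. Mann, R. Potrie, \emph{Exotic codimension one Anosov flows}. arXiv:2605.25082.
\bibitem[Fr]{Fr} S. Frankel, \emph{Quasigeodesic flows and sphere-filling curves}. Geom. Topol. 19 (2015).
\bibitem[Fra]{Fra} J. Franks, \emph{Anosov diffeomorphisms}. Proc. Sympos. Pure Math. 14 (1970).
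\bibitem[GMRS]{GMRS} R. Gitik, M. Mitra, E. Rips, M. Sageev, \emph{Widths of subgroups}. Trans. Amer. Math. Soc. 350 (1998).
\bibitem[GT]{GT} M. Gromov, W. Thurston, \emph{Pinching constants for hyperbolic manifolds}. Invent. Math. 89 (1987).
\bibitem[Ha]{Ha} D. Hart, \emph{On the smoothness of generators}. Topology 22 (1983).
\bibitem[HI]{HI} E. Heintze, H.-C. Im Hof, \emph{Geometry of horospheres}. J. Differential Geom. 12 (1977).
\bibitem[Ka]{Ka} I. Kapovich, \emph{The combination theorem and quasiconvexity}. Internat. J. Algebra Comput. 11 (2001).
\bibitem[Kn]{Kn} G. Knieper, \emph{On the asymptotic geometry of nonpositively curved manifolds}. Geom. Funct. Anal. 7 (1997).
\bibitem[Ma]{Ma} S. Matsumoto, \emph{Some remarks on foliated $S^1$ bundles}. Invent. Math. 90 (1987).
\bibitem[Mi]{Mi} M. Mitra, \emph{Cannon--Thurston maps for hyperbolic group extensions}. Topology 37 (1998).
\bibitem[Ne]{Ne} S. Newhouse, \emph{On codimension one Anosov diffeomorphisms}. Amer. J. Math. 92 (1970).
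\end{thebibliography}

\end{document}
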